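\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\law}{law}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F_L}
\newcommand{\SU}{\mathcal{SU}_N}
\newcommand{\U}{\mathbf U}
\newcommand{\g}{\mathfrak g}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\nm}[1]{|\!|\!|#1|\!|\!|}

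\title[Strong asymptotic freeness in large representations]
{Strong asymptotic freeness of Haar unitaries in representations of
dimension $\exp(N^{2-\eps})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that independent Haar distributed elements of $\SU$ are strongly
asymptotically free, simultaneously in all nontrivial irreducible
representations of dimension at most $\exp(N^\alpha)$, for every $\alpha<2$.
This was known for $\alpha<1/3$. In particular, in tensor powers with up to
$N^{2-\eps}$ legs, invariant vectors are the only obstruction to strong
asymptotic freeness. The proof is an induction on $\alpha$, based on random
sampling of the legs and on Fell's absorption principle.

We also obtain a statement with no restriction on the dimension: in any
nontrivial irreducible representation, the proportion of outliers is at most
$\exp(-N^{2-\eps})$ with overwhelming probability.
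\end{abstract}

\maketitle

\section{Introduction}

\subsection{Norm Absorption in Tensor Powers}

Fix $L\ge2$, and let $\lambda$ be the regular representation of the free
group $\F$. By Fell's absorption principle, every tensor power of $\lambda$
is a multiple of $\lambda$. The norm of a polynomial in free Haar unitaries
is therefore unchanged when each variable is replaced by its $K$-th tensor
power, however large $K$ is. This paper asks how much of that survives in
finite dimension.

Independent $N\times N$ Haar unitary matrices $U_1,\dots,U_L$ are
\emph{strongly asymptotically free}: the norm of any $*$-polynomial in them
converges to its norm in free Haar unitaries (Collins and Male \cite{CM}).
Collins, Gaudreau Lamarre and Male \cite{CGM} studied tensor powers of these
matrices. They proved asymptotic freeness with respect to a large class of
states, and in irreducible representations of fixed signature. They then
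asked about the strong version, and noted that it fails for
$U_\ell\otimes\overline{U_\ell}$ because of an invariant vector
\cite[Section 6.1]{CGM}. The natural problem is to decide whether invariant
vectors are the only obstruction.

\subsection{Representation Theory}

Let $\widehat G_N$ be the set of nontrivial irreducible representations
$(\pi,V_\pi)$ of the special unitary group $\SU$, and write
$d_\pi=\dim V_\pi$. For $\U=(U_1,\dots,U_L)\in\SU^L$ and $g\in\F$, let
$g(\U)$ be the word $g$ evaluated at $\U$. A $*$-polynomial in unitaries is
an element $y=\sum_gy_gg$ of $\C[\F]$, and we set
\[
 y_\pi(\U)=\sum_gy_g\,\pi\big(g(\U)\big).
\]
From now on, $\U_N$ is an $L$-tuple of independent Haar distributed elements
of $\SU$. We ask for which $\alpha$ it holds almost surely that, for all
$y\in\C[\F]$,
\begin{equation}\label{eq:main}
 \lim_{N\to\infty}\ \max_{\pi\in\widehat G_N,\ d_\pi\le\exp(N^\alpha)}
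 \Big|\,\|y_\pi(\U_N)\|-\|\lambda(y)\|\,\Big|=0.
\end{equation}

Bordenave and Collins \cite{BC} proved strong asymptotic freeness for
signatures with up to $c\log N/\log\log N$ boxes. The first positive exponent
is due to Magee and de la Salle.

\begin{theorem}[{\cite[Corollary 1.2]{MdlS}}]\label{th:MdlS}
For every $0<\alpha<1/42$, \eqref{eq:main} holds almost surely for all $y$.
\end{theorem}

Chen, Garza-Vargas and van Handel \cite{CGvH} extended the range to
$\alpha<1/3$, which to our knowledge is the best previous result. Both proofs
expand expected characters of words in powers of $1/N$.

There is a basic difficulty in going much further. In the $K$-th symmetric
power, the map $U\mapsto\pi(U)$ has Lipschitz constant of order $K$, so
concentration of measure says nothing about norms once $K\gg\sqrt N$.
Moreover, the moment method needs words of length at least $\log d_\pi$, which
exceeds $N$ when $\alpha>1$.

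\subsection{Main Result and Corollaries}

\begin{theorem}\label{th:main}
For every $0<\alpha<2$, \eqref{eq:main} holds almost surely for all
$y\in\C[\F]$.
\end{theorem}

\begin{remark}
The theorem covers all exterior powers of $\C^N$, all symmetric powers of
degree at most $\exp(N^{1-\eps})$, and all signatures whose entries are
bounded by $N^{1-\eps}$. The exponent $2$ is that of $\dim\SU$: the
logarithm of the size of the matrices may be nearly as large as the number of
random parameters.
\end{remark}

For tensor powers, we obtain the following.

\begin{corollary}\label{cor:tensor}
Let $0<\alpha<2$, and let $U_1,\dots,U_L$ be independent $N\times N$ Haar
unitary matrices. Let $W_\ell$ be the restriction of
$U_\ell^{\otimes K_1}\otimes\overline{U_\ell}^{\otimes K_2}$ to the
orthogonal complement of the $\SU$-invariant vectors. Almost surely,
$(W_1,\dots,W_L)$ is strongly asymptotically free, uniformly over
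$1\le K_1+K_2\le N^\alpha$. In particular, uniformly in this range,
\[
 \Big\|\sum_{\ell=1}^L(W_\ell+W_\ell^*)\Big\|\longrightarrow2\sqrt{2L-1}.
\]
\end{corollary}

Thus two Haar unitaries and their inverses form a tensor product expander, in
the sense of Hastings and Harrow \cite{HH}, of order $N^{2-\eps}$ and with
asymptotically optimal spectral gap.

Our last result applies to all representations. We write $O(N^{-\infty})$ for
a quantity that is $O(N^{-C})$ for every $C$. An event holds \emph{with
overwhelming probability} if its complement has probability $O(N^{-\infty})$.

\begin{theorem}\label{th:all}
Let $\alpha<2$, $\delta>0$ and $y\in\C[\F]$, and let $\pi_N\in\widehat G_N$
be an arbitrary sequence. With overwhelming probability, the proportion of
singular values of $y_{\pi_N}(\U_N)$ that exceed $\|\lambda(y)\|+\delta$ is
at most $\exp(-N^\alpha)$.
\end{theorem}

\subsection{Organization of Paper}

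Section \ref{sec:background} collects the tools. In Section
\ref{sec:outliers}, we show that a spectral gap in smaller representations
forces outlier eigenvectors in a larger one to be equidistributed. Section
\ref{sec:main} uses this to rule out the outliers, and proves Theorem
\ref{th:main}. Section \ref{sec:cor} proves the other two results, and
Section \ref{sec:discussion} describes what remains open.

\section{Background}\label{sec:background}

We write $\Tr$ for the trace and $\tr$ for the normalized trace. The operator
and Hilbert--Schmidt norms of a matrix $X$ are $\|X\|$ and $|X|_2$, and its
traceless part is $X^\circ=X-\tr X$.

\subsection{The Free Group}

We allow matrix coefficients. If $y=\sum_gy_g\otimes g$ belongs to
$\mathrm M_q(\C)\otimes\C[\F]$ and $\rho$ is a unitary representation of
$\F$, then $\rho(y)=\sum_gy_g\otimes\rho(g)$, and similarly for $y_\pi(\U)$.

We use two results of Haagerup \cite{Ha}. First, if $y\in\C[\F]$ is supported
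on words of length at most $R$, then
\begin{equation}\label{eq:RD}
 \|y\|_{\ell^2}\le\|\lambda(y)\|\le(R+1)^{3/2}\|y\|_{\ell^2}.
\end{equation}
Second, $g\mapsto e^{-\eta|g|}$ is positive definite for $\eta>0$. Let
$\kappa_\eta$ be the associated cyclic representation, and put
$T_\eta y=\sum_ge^{-\eta|g|}y_g\otimes g$. Compressing to the cyclic vector
gives
\begin{equation}\label{eq:compress}
 \|\rho(T_\eta y)\|\le\|(\rho\otimes\kappa_\eta)(y)\|.
\end{equation}
If $2i\eta>\log(2L-1)$, then $\kappa_\eta^{\otimes i}$ has a total set of
vectors with square summable coefficients. It is therefore contained in a
multiple of $\lambda$ \cite[13.8.6]{Di}. Since $\rho\otimes\lambda$ is a
multiple of $\lambda$ by Fell's principle \cite[Proposition 8.1]{Pi03}, we
get, for such $i$ and every $\rho$,
\begin{equation}\label{eq:Fell}
 \|(\rho\otimes\kappa_\eta^{\otimes i})(y)\|\le\|\lambda(y)\|.
\end{equation}

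\subsection{Signatures and Casimir Operators}

Let $\g$ be the space of traceless Hermitian $N\times N$ matrices and $\g_\C$
its complexification. Let $n=N^2-1$, and let $(T_a)_{a\le n}$ be a basis of
$\g$ with $\Tr T_aT_b=\delta_{ab}$. For a representation $\nu$ of $\SU$, let
$J_\nu$ be the complex linear representation of $\g_\C$ such that
$\nu(e^{iX})=e^{iJ_\nu(X)}$ for $X\in\g$. If $\nu$ is irreducible, the
Casimir operator $\sum_aJ_\nu(T_a)^2$ is a scalar $c_\nu$, which equals $2N$
in the adjoint representation. For $M\in\End(\g_\C)$ and $X,Y\in\g_\C$,
\begin{equation}\label{eq:column}
 \sum_aJ_\nu(MT_a)^*J_\nu(MT_a)\le\|M\|^2c_\nu,\qquad
 \tr J_\nu(X)J_\nu(Y)=\frac{c_\nu}n\Tr XY.
\end{equation}

The signature $\Lambda_1\ge\dots\ge\Lambda_N$ of $\pi\in\widehat G_N$ is
defined up to an additive constant. We normalize it by
$\Lambda_{\lceil N/2\rceil}=0$ and put $k_\pi=\sum_i|\Lambda_i|\ge1$. We
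usually drop the index $\pi$. Recall that
\begin{equation}\label{eq:Weyl}
 d=\prod_{i<j}\Big(1+\frac{\Lambda_i-\Lambda_j}{j-i}\Big),\qquad
 c=\sum_{i<j}\Big(\frac{(\Lambda_i-\Lambda_j)^2}N+\Lambda_i-\Lambda_j\Big).
\end{equation}
The positive and negative parts of $\Lambda$ give partitions $\Lambda^\pm$ of
sizes $k_\pm$, with $k_++k_-=k$. We fix equivariant inclusions
\begin{equation}\label{eq:legs}
 V_\pi\subset V_{\Lambda^+}\otimes\overline{V_{\Lambda^-}}\subset
 \mathcal H:=(\C^N)^{\otimes k_+}\otimes(\overline{\C^N})^{\otimes k_-}.
\end{equation}
The factors of $\mathcal H$ are called positive and negative \emph{legs}.

\begin{lemma}\label{lem:weights}
Every $\pi\in\widehat G_N$ satisfies $\log d\le k\log N$, $k\le Nd$, and
\begin{gather*}
 \tfrac12\big(|\Lambda|_2^2+Nk\big)\le c\le|\Lambda|_2^2+Nk,\\
 \tfrac12\min(k,N)\le Nk^2/c\le\min(8\log d,\,2N^2).
\end{gather*}
Moreover, $\sum_{\pi\in\widehat G_N}d_\pi^{-8}\le4$.
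\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:legs}. The second holds because
$d>\Lambda_1-\Lambda_N$, by restriction to $\mathcal{SU}_2$. If
$\Lambda_i\ne0$, at least $N/2$ indices $j$ satisfy $\Lambda_i\Lambda_j\le0$.
With \eqref{eq:Weyl}, this gives the bounds on $c$, and also (as in
\cite[Section 2]{MdlS})
\[
 \log d\ge\frac N4\sum_i\log\Big(1+\frac{|\Lambda_i|}N\Big)
 \ge\frac N4\sum_i\frac{|\Lambda_i|}{N+|\Lambda_i|}.
\]
By Cauchy--Schwarz, the last sum is at least
$k^2/(Nk+|\Lambda|_2^2)\ge k^2/(2c)$. The other bounds on $Nk^2/c$ follow
from $k^2/N\le|\Lambda|_2^2\le k^2$. Finally, the display gives
$d^{-8}\le\prod_i(1+|\Lambda_i|)^{-2}$. Summing over all pairs of partitions
yields $\prod_{j\ge2}(1-j^{-2})^{-2}=4$.
\end{proof}

\subsection{Concentration of Measure}

If $f:\SU^L\to\C$ is $1$-Lipschitz for the Hilbert--Schmidt metric, then
\cite[Theorem 5.17]{Me}
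\begin{equation}\label{eq:conc}
 \PP\big(|f(\U_N)-\E f(\U_N)|>u\big)\le Ce^{-Nu^2/C}.
\end{equation}

\begin{lemma}\label{lem:traces}
With overwhelming probability, $|\tr g(\U_N)|\le N^{-1/2}$ for all $g$ with
$1\le|g|\le\log N$.
\end{lemma}

\begin{proof}
The function $\tr g$ is $|g|N^{-1/2}$-Lipschitz. By \eqref{eq:conc} and a
union bound, it suffices to show that $|\E\tr g|\le1/N$ for large $N$. We use
induction on $|g|$, and may assume that $g$ is cyclically reduced.
Differentiate $\Tr(T_ag)$ along left multiplication of the first letter by
$e^{iuT_a}$, sum over $a$, and use the invariance of Haar measure. Since
$\sum_a\Tr(T_aXT_aY)=\Tr X\Tr Y-N^{-1}\Tr XY$, we obtain
\[
 \E\tr g=\sum\pm\,\E[\tr g'\tr g'']+O(|g|/N^2).
\]
The sum has at most $|g|$ terms, and $g',g''$ are nontrivial shorter words.
By induction and \eqref{eq:conc}, each term is $O(N^{-2}\log^2N)$.
\end{proof}

\section{Outliers on tensor spaces}\label{sec:outliers}

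\subsection{Proof Overview Part 1}

Assume that the theorem is known up to dimension $\exp(N^\alpha)$, and let
$\Phi$ be an outlier eigenvector in a slightly larger representation $\pi$.
We show that operators of low degree in $J_\pi$ have about the same size on
$\Phi$ as they have for the trace.

To do so, we look at $\Phi$ through a random sample of the legs. The sample
is small enough for the assumed spectral gap to apply to it, and large enough
to detect an atypical value of the operator. Using a single sample would cost
a square root in the spectral bound, which an induction cannot afford. Using
two disjoint samples costs nothing (Lemma \ref{lem:two}).

\subsection{Setting and Statements}\label{sec:setting}

A \emph{weight} is a nonzero self-adjoint $w\in\C[\F]$ with nonnegative
coefficients. We put $s_w=2\|\lambda(w)\|$. An element
$x\in\mathrm M_q(\C)\otimes\C[\F]$ is \emph{dominated} by $w$ if $x=x^*$ and
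$\|x_g\|\le w_g$ for all $g$.

Fix a weight $w$ and $\beta\in(1,2)$, and let
$\vartheta=\frac15\min(\frac1{50},2-\beta)$. Fix also
$0<\eps\le\vartheta/4$, $\alpha\in(0,2)$ and $s>s_0>s_w$, and set
\[
 B=N^\eps,\qquad\hbar=N^{-\vartheta}.
\]

\begin{definition}
A tuple $\U\in\SU^L$ is \emph{good} if it satisfies the conclusion of Lemma
\ref{lem:traces} and $\|w_\nu(\U)\|\le s_0$ for all $\nu\in\widehat G_N$ with
$\log d_\nu\le N^\alpha$. A pair $(\pi,p)\in\widehat G_N\times\mathbb N$ is
\emph{admissible} if
\[
 Nk^2/c\le8N^{\alpha+\eps},\qquad k\ge N^{1/50},\qquad
 1\le p\le10\min(N^\beta,k\log N).
\]
\end{definition}

Until the end of Section \ref{sec:perturb}, $\U$ is a deterministic good
tuple, $(\pi,p)$ is admissible, $x$ is dominated by $w$, and $N$ is large.
The \emph{outlier projection} on $\C^q\otimes V_\pi$ is
\[
 Q=\one\big[\,|x_\pi(\U)|\ge s\,\big].
\]
We extend it by zero to $\C^q\otimes\mathcal H$. All estimates are uniform in
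$\U,\pi,p$ and $x$.

We write $f\prec f'$ if $f\le N^{C\eps}f'$ for $N\ge N_0$. The threshold
$N_0$ may depend on all the fixed parameters. The constant $C$ may depend
only on the number of factors in the products under consideration. In
particular, \emph{$C$ does not depend on $\eps,\alpha,s$ or $s_0$}.

For $X\in\mathrm M_N(\C)$, let $X^{[j]}$ act on leg $j$ by $X$ if the leg is
positive and by $-X^t$ otherwise. For a set $I$ of legs, let
$J_I(X)=\sum_{j\in I}X^{[j]}$, and let $J_I^\pm(X)$ be the same sum over the
positive or negative legs of $I$. The corresponding Casimir operators are
$\Omega_I$ and $\Omega_I^\pm$. We omit $I$ when it contains all legs. Note
that
\begin{equation}\label{eq:sameleg}
 \sum_{j\in I}X^{[j]}Y^{[j]}
 =|I|\tr XY+J_I^+\big((XY)^\circ\big)-J_I^-\big((YX)^\circ\big).
\end{equation}

Define the sampling rate and the mean sample size by
\[
 \gamma=\frac{kN}{B^2c},\qquad m=\gamma k,\qquad\text{so that}\qquad
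 \gamma^2c=\frac{mN}{B^2}.
\]
By Lemma \ref{lem:weights}, $\gamma\le2/B^2$ and $m\ge\min(k,N)/(2B^2)$.
Admissibility then gives
\begin{equation}\label{eq:small}
 m\le8N^{\alpha-\eps},\qquad
 \frac1m+\frac1N+\frac p{mN}+\frac p{N^2}\le\hbar^4.
\end{equation}
Put each leg independently in $I_1$, in $I_2$, or in neither, with
probabilities $\gamma$, $\gamma$ and $1-2\gamma$. Let $I$ denote either
sample. Then $\E\Omega_I=\gamma^2\Omega+\gamma(1-\gamma)kn/N$, and similarly
for $\Omega_I^\pm$. On $V_{\Lambda^+}\otimes\overline{V_{\Lambda^-}}$ we have
$\Omega^\pm\le|\Lambda|_2^2+Nk\le2c$. Hence
\begin{equation}\label{eq:meanCas}
 \E\Omega_I\le2mN\ \text{ on }V_\pi,\qquad
 \E\Omega_I^\pm\le3mN\ \text{ on }V_{\Lambda^+}\otimes\overline{V_{\Lambda^-}}.
\end{equation}

We use the normalized operators $\J=J/\sqrt c$ and
$\J_I=J_I/(\gamma\sqrt c)$, and likewise $\J^\pm$ and $\J_I^\pm$. Their
arguments are measured in the norm
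\[
 \nm X=\frac{|X|_2}N+\frac{\|X\|}{\hbar\sqrt{mN}}.
\]
This norm is $O(1)$ on the convex set
$\mathcal T=\{X\in\g:\|X\|\le10\sqrt N\}$. Since $\nm{XY}\le\|X\|\,\nm Y$, we
have
\begin{equation}\label{eq:product}
 \frac{\nm{(XY)^\circ}}{\sqrt c}\le\frac{\nm{(XY)^\circ}}{\gamma\sqrt c}
 \le2B\hbar\,\nm X\,\nm Y.
\end{equation}

\begin{proposition}[Products]\label{prop:linear}
Let $j\ge1$. For all $X_1,\dots,X_j\in\g_\C$, all choices of signs, and every
unit vector $\Phi\in\ran Q$, both
\[
 \|\J^\pm(X_1)\cdots\J^\pm(X_j)\Phi\|\quad\text{and}\quad
 \big(\E\|\J_I^\pm(X_1)\cdots\J_I^\pm(X_j)\Phi\|^2\big)^{1/2}
\]
are $\prec\nm{X_1}\cdots\nm{X_j}$.
\end{proposition}

For centered sums of squares there is further cancellation.

\begin{proposition}[Sums of Squares]\label{prop:quad}
Let $\mu$ be a finite real signed measure on $\mathcal T$ with
$\int\Tr X^2\,d\mu(X)=0$, and define $t\ge0$ by
\[
 t^2=\iint\Big(\frac{|\Tr XX'|}{N^2}+\hbar\Big)\,d|\mu|(X)\,d|\mu|(X').
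\]
Then $\big\|\int\J(X)^2\,d\mu(X)\;Q\big\|\prec t$.
\end{proposition}

\subsection{A Two-Sample Inequality}

For an operator $E$ on some of the legs, let $\overline E$ be its average
under conjugation by $\SU$.

\begin{lemma}\label{lem:two}
Let $I_1,I_2$ be disjoint sets of at most $2m$ legs, and let $E_i$ be a
projection acting on the legs $I_i$, with $\|\overline{E_i}\|\le\tau$. For
every $R\ge1$,
\[
 \|E_1E_2Q\|^2\le(s_0/s)^{2R}+\tau\,(\|w\|_{\ell^1}/s)^{2R}.
\]
In particular, if $\tau=O(N^{-\infty})$, then $\|E_1E_2Q\|=O(N^{-\infty})$.
\end{lemma}

\begin{proof}
Let $S,S'$ be rectangular matrices of the same size. The polar decomposition
gives $S=|S^*|^{1/2}u|S|^{1/2}$, and similarly for $S'$. By Cauchy--Schwarz,
\[
 |\Tr S^*S'|^2\le\Tr\big(|S|\,|S'|\big)\,\Tr\big(|S^*|\,|S'^*|\big),
\]
a variant of an inequality of Araki and Yamagami \cite{AY}. Now let
$\Psi,\Psi'\in\C^q\otimes\mathcal H$ be unit vectors, with reduced density
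matrices $\varrho_i,\varrho_i'$ on the legs $I_i$. View them as matrices,
with rows indexed by the legs $I_1$ and columns by everything else. The
quantity $\Tr\sqrt\varrho\sqrt{\varrho'}$ does not decrease under partial
traces, by Lieb's concavity theorem \cite{Li,Uh}. Therefore
\begin{equation}\label{eq:affinity}
 |\langle\Psi,\Psi'\rangle|
 \le\prod_{i=1,2}\Big(\Tr\sqrt{\varrho_i}\sqrt{\varrho_i'}\Big)^{1/2}
 \le\frac12\sum_{i=1,2}\Tr\sqrt{\varrho_i}\sqrt{\varrho_i'}.
\end{equation}

Take a unit vector $\Psi\in\ran E_1E_2$, and let $u_g$ denote the action of
$g(\U)$ on the legs. We have $Q\le s^{-2R}\sum_g(x^{2R})_g\otimes u_g$ and
$\|(x^{2R})_g\|\le(w^{2R})_g$. Every contraction of $\C^q$ is an average of
unitaries, and these do not change the reduced density matrices. So
\eqref{eq:affinity} gives
\[
 \langle\Psi,Q\Psi\rangle\le\frac1{2s^{2R}}\sum_{i=1,2}\sum_g(w^{2R})_g
 \Tr\big(\sqrt{\varrho_i}\,u_g\sqrt{\varrho_i}\,u_g^*\big).
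\]
The inner sum is a matrix coefficient of $w^{2R}$ at the unit vector
$\sqrt{\varrho_i}$ of the conjugation representation. That representation has
dimension at most $N^{4m}\le\exp(N^\alpha)$. Since $\U$ is good, the inner
sum is at most $s_0^{2R}+\|w\|_{\ell^1}^{2R}|Y|_2^2$, where $Y$ is the
average of $\sqrt{\varrho_i}$ under conjugation. Finally,
$\sqrt{\varrho_i}=E_i\sqrt{\varrho_i}$, whence
\[
 |Y|_2^2=\Tr(YE_i\sqrt{\varrho_i})\le(\Tr Y^2E_i)^{1/2}
 =(\Tr Y^2\overline{E_i})^{1/2}\le\sqrt\tau\,|Y|_2.
\]
This proves the inequality. For the last assertion, take
$R=\lceil C\log N\rceil$ with $C$ arbitrary.
\end{proof}

\subsection{Proof of Proposition \ref{prop:linear}}

Let $P$ be a projection of rank $r\ge1$ in $\C^N$, and put
$\sigma_r=1+\sqrt{mr/N}$.

\subsubsection{Tails for the Trace}

Let $\nu$ be an irreducible constituent of $(\C^N)^{\otimes l}$, with
$l\le2m$ and $c_\nu\le100mN$. We claim that
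\begin{equation}\label{eq:reflin}
 \tr\one\big[\,|J_\nu(P^\circ)|>B\sigma_r/2\,\big]=O(N^{-\infty}).
\end{equation}
Let $(l_1,\dots,l_N)$ be the weight of a uniformly chosen vector in a weight
basis of $V_\nu$, and let $b_i=l_i-l/N$. The $b_i$ are exchangeable and sum
to zero, and $J_\nu(P^\circ)$ is distributed as $b_1+\dots+b_r$. By
\eqref{eq:column}, $\E b_1^2\le100m/N$.

By the branching rule, $\PP(l_1=j)$ is proportional to the skew Schur
function $s_{\nu/(j)}(1^{N-1})$, and the support of $l_1$ is an interval.
Lam, Postnikov and Pylyavskyy \cite{LPP} proved Okounkov's conjecture, a
special case of which says that
$s_{\nu/(j)}^2-s_{\nu/(j-1)}s_{\nu/(j+1)}$ is Schur nonnegative. So the law
of $l_1$ is log-concave, and hence so are its two tail sequences. By
Chebyshev's inequality, each tail drops from $3/4$ to $1/4$ over a distance
$O(1+\sqrt{m/N})$. It therefore decays exponentially on that scale. With
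overwhelming probability, it follows that
\[
 \max_i|b_i|\le b_*:=(1+\sqrt{m/N})\log^2N\le\sigma_r\log^2N.
\]
Since $\sum_i|b_i|\le4m$, on this event we also have
\[
 \frac1N\sum_ib_i^2\le\min\Big(b_*^2,\frac{4mb_*}N\Big)\le\frac{8m}N\log^4N.
\]
Given the multiset $\{b_i\}$, the sum $b_1+\dots+b_r$ is a sample without
replacement. Bernstein's inequality applies to such sums
\cite[Theorem 4]{Ho}, and gives \eqref{eq:reflin}.

\subsubsection{Tails for an Outlier}

We treat positive legs; negative legs are handled in the same way. Let
$\Delta=\gamma|J^+(P^\circ)|$, so that $0\le\Delta\le m$. The operators
$(P^\circ)^{[j]}$ commute. On each of their joint eigenspaces,
$J_I^+(P^\circ)$ is a sum of independent real random variables bounded by
$1$, with
\begin{equation}\label{eq:binomial}
 |\E J_I^+(P^\circ)|=\Delta,\qquad
 \operatorname{Var}J_I^+(P^\circ)\le\gamma\big(J^+(P)+k_+r/N\big)
 \le\Delta+2\sigma_r^2.
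\end{equation}
Let $\Phi'=\one[\Delta>B\sigma_r]\Phi$, which lies in
$\C^q\otimes V_{\Lambda^+}\otimes\overline{V_{\Lambda^-}}$, and let
\[
 E_i=\one\big[\,|I_i|\le2m,\ \ \Omega_{I_i}^+\le100mN,\ \
 |J_{I_i}^+(P^\circ)|>B\sigma_r/2\,\big].
\]
The operators appearing in $E_1$ and $E_2$ commute with each other and with
$\Delta$. In the state defined by $\Phi'$, averaged over the sampling, the
three conditions fail with probabilities $o(1)$, at most $3/100$, and $o(1)$.
Here we used Chebyshev's inequality, \eqref{eq:meanCas} and
\eqref{eq:binomial}. Thus
\[
 \tfrac12\|\Phi'\|^2\le\E\|E_1E_2\Phi'\|^2\le\E\|E_1E_2\Phi\|^2.
\]
By Schur's lemma and \eqref{eq:reflin}, $\|\overline{E_i}\|=O(N^{-\infty})$.
Lemma \ref{lem:two} now gives $\|\Phi'\|=O(N^{-\infty})$.

Consequently, in the state $\Phi$, every $L^j$ norm of $\Delta$ is
$\prec\sigma_r$. By \eqref{eq:binomial} and Bernstein's inequality, the same
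holds for $J_I^+(P^\circ)$, if the $L^j$ norm includes the average over $I$.

\subsubsection{From Projections to Products}

Every $X\in\g$ can be written as
\[
 X=\int_0^{\|X\|}\big(\one[X>u]^\circ-\one[X<-u]^\circ\big)\,du.
\]
These projections commute, and have rank at most $\min(N,|X|_2^2/u^2)$. By
Minkowski's inequality, the $L^j$ norms of $\J^\pm(X)$ and $\J_I^\pm(X)$ in
the state $\Phi$ are
\[
 \prec\frac{\|X\|+\sqrt{m/N}\,|X|_2\log N}{\gamma\sqrt c}\prec\nm X.
\]
The same follows for the commuting sums $\J^+(X)+\J^-(X')$ and their sampled
versions. By polarization and linearity, the proposition holds for
symmetrized products. A product differs from its symmetrization by shorter
products, in which two arguments are replaced by their commutator divided by
$\sqrt c$ or $\gamma\sqrt c$. We conclude by \eqref{eq:product} and induction
on $j$.\qed

\subsection{Proof of Proposition \ref{prop:quad}}

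By homogeneity, we may assume that $|\mu|$ is a probability measure, so that
$t^2\ge\hbar$. Put
\[
 S=\int\J(X)^2\,d\mu(X),\qquad S_I=\int\J_I(X)^2\,d\mu(X).
\]

\subsubsection{Tails for the Trace}

Let $\nu$ be irreducible with $c_\nu\le100mN$. Write $J_a=J_\nu(T_a)$,
$\K=J_\nu/\sqrt{mN}$, $\K_a=\K(T_a)$ and $\|f\|_j=(\tr|f|^j)^{1/j}$. In this
step, $\lesssim$ hides constants that depend only on $j$. We claim that
\begin{equation}\label{eq:refquad}
 \Big\|\int\K(X)^2\,d\mu(X)\Big\|_j\lesssim t\qquad\text{for all }j.
\end{equation}

We use the usual passage from a Poincar\'e inequality to moments; see
\cite{HT} for matrix-valued functions. Let
$\Gamma(f)=\sum_e[J_e,f]^*[J_e,f]$. Nonzero Casimir eigenvalues are at least
$N/2$ by Lemma \ref{lem:weights}, so
$\|f-\tr f\|_2^2\le\frac2N\tr\Gamma(f)$. Let $f$ be Hermitian and traceless,
and apply this to $f^j$. For Hermitian $Z$, the arithmetic-geometric mean
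inequality in an eigenbasis of $f$ gives
$\|f^iZf^{j-1-i}\|_2^2\le\tr Z^2f^{2j-2}$. We obtain
\[
 \|f\|_{2j}^{2j}\le\|f\|_j^{2j}
 +\frac{2j^2}N\|\Gamma(f)\|_j\|f\|_{2j}^{2j-2}.
\]
By induction over powers of two $j$, every Hermitian $f$ satisfies
\begin{equation}\label{eq:poincare}
 \|f-\tr f\|_{2j}^2\lesssim N^{-1}\|\Gamma(f)\|_j.
\end{equation}
We apply this three times.

First, for $X\in\mathcal T$, \eqref{eq:column} gives
$\Gamma(\K(X))\le400\|X\|^2$. Hence
\begin{equation}\label{eq:Kone}
 \|\K(X)\|_j\lesssim1.
\end{equation}

Second, let $f=\sum_{a,b}M_{ab}\K_a\K_b$. Then
\[
 [J_e,f]=\sum_{a,b}(M_{ab}+M_{ba})[J_e,\K_a]\K_b
 -\frac{\K(M'T_e)}{\sqrt{mN}},
\]
where $M'=\sum_{a,b}M_{ab}\ad T_a\ad T_b$ has norm at most $2N\|M\|$. Up to
sign, the block matrix $([J_e,J_a])_{e,a}$ is $\sum_b\ad T_b\otimes J_b$. Its
eigenvalues are $(c_{\nu'}-c_\nu-2N)/2$, where $\nu'$ is a constituent of
$\g_\C\otimes V_\nu$. The highest weights of $\nu'$ and $\nu$ differ by a
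root or by zero. By \eqref{eq:Weyl}, these eigenvalues are
$O(N+\sqrt{c_\nu})$. With \eqref{eq:column}, we get
$\|\Gamma(f)\|\lesssim\|M\|^2(N/m+1)$. Applying \eqref{eq:poincare} to the
real and imaginary parts of $f$, and using \eqref{eq:small}, we find
\begin{equation}\label{eq:Ktwo}
 \|f-\tr f\|_j\lesssim\hbar^2\|M\|.
\end{equation}

Third, let $f=\int\K(X)^2d\mu(X)$, which is traceless by \eqref{eq:column}.
We have
\[
 [J_e,\K(X)^2]=2\K([T_e,X])\K(X)+\frac{\K([X,[T_e,X]])}{\sqrt{mN}}.
\]
Therefore, by \eqref{eq:column},
\[
 N^{-1}\Gamma(f)\le8\iint\K(X)\,H(X,X')\,\K(X')\,d\mu(X)\,d\mu(X')+O(1/m),
\]
where $H(X,X')=N^{-1}\sum_e\K([T_e,X])^*\K([T_e,X'])$. This operator has the
form considered in \eqref{eq:Ktwo}, with $\|M\|\le400$, and its normalized
trace is $2c_\nu\Tr(XX')/(mNn)$. Thus
$\|H(X,X')\|_j\lesssim N^{-2}|\Tr XX'|+\hbar^2$. H\"older's inequality,
\eqref{eq:Kone} and \eqref{eq:poincare} now give \eqref{eq:refquad}.

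\subsubsection{The Sampling Error}

Let $\Phi\in\ran Q$ be a unit vector. We claim that
\begin{equation}\label{eq:sampling}
 \E\|(S_I-S)\Phi\|^2\prec t^2.
\end{equation}
The bias is
\[
 \E S_I-S=\frac{1-\gamma}{\gamma c}\int\sum_j(X^{[j]})^2\,d\mu(X).
\]
Expand it by \eqref{eq:sameleg}. The scalar term integrates to zero. The
other terms have norm $\prec\hbar$ on $\Phi$, by \eqref{eq:product} and
Proposition \ref{prop:linear}.

By the Efron--Stein inequality, the variance of $S_I\Phi$ is at most
$\E\sum_{j\in I}\|(S_I-S_{I\setminus\{j\}})\Phi\|^2$. For $j\in I$,
\[
 S_I-S_{I\setminus\{j\}}=\frac2{\gamma\sqrt c}\int X^{[j]}\J_I(X)\,d\mu(X)
 -\frac1{\gamma^2c}\int(X^{[j]})^2\,d\mu(X).
\]
The second term has norm $O(B^2/m)$, so it contributes $\prec1/m$. The first
term contributes a constant times
\[
 \iint\E\Big\langle\J_I(X)\Phi,\
 \frac1{\gamma^2c}\sum_{j\in I}X^{[j]}X'^{[j]}\ \J_I(X')\Phi\Big\rangle
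 \,d\mu(X)\,d\mu(X').
\]
Use \eqref{eq:sameleg} again. The scalar term is
$B^2(|I|/m)N^{-2}\Tr XX'$, and $\E|I|^2\le2m^2$. By Cauchy--Schwarz,
\eqref{eq:product} and Proposition \ref{prop:linear}, the integrand is
$\prec N^{-2}|\Tr XX'|+\hbar$ in absolute value. This proves
\eqref{eq:sampling}.

\subsubsection{Comparison of the Two Samples}

Choose $t'$ with $B^3t\le t'\prec t$ such that the left side of
\eqref{eq:sampling} is at most $t'^2$. Let
\[
 Z_i=\one\big[\,|I_i|\le2m,\ \Omega_{I_i}\le100mN\,\big],\qquad
 E_i=Z_i\one\big[\,|S_{I_i}|>t'\,\big],
\]
and $\Xi_i=E_iS_{I_i}\Phi$. On an irreducible constituent of the legs $I_i$,
we have $\J_{I_i}=B\K$. So \eqref{eq:refquad} and Markov's inequality give
$\|\overline{E_i}\|=O(N^{-\infty})$. As $\|Z_iS_{I_i}\|\le N^3$, Lemma
\ref{lem:two} yields
\[
 |\langle\Xi_1,\Xi_2\rangle|\le N^6\|E_1E_2\Phi\|=O(N^{-\infty}).
\]
On the other hand,
\[
 S\Phi-\Xi_i=(1-Z_i)S\Phi+Z_i(S-S_{I_i})\Phi+(Z_i-E_i)S_{I_i}\Phi.
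\]
By \eqref{eq:meanCas} and Markov's inequality, the $L^2$ norm of this vector
over the sampling is at most $u:=\frac15\|S\Phi\|+2t'$. Hence $\Xi_1-\Xi_2$
has $L^2$ norm at most $2u$. By near orthogonality, so does $\Xi_1+\Xi_2$, up
to $O(N^{-\infty})$. It follows that $2\|S\Phi\|\le4u+O(N^{-\infty})$, and so
$\|S\Phi\|\prec t$.\qed

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

\subsection{Proof Overview Part 2}

We multiply each $U_\ell$ by a small Gaussian rotation, which moves
$\pi(U_\ell)$ by a small constant on typical vectors. The rotation involves
about $N^2$ Gaussian variables, whereas a moment of order $\log d\ll N^2$
already controls an operator norm. Together with the equidistribution of
outliers, this allows us to replace the rotation by its mean on the range of
$Q$ (Proposition \ref{prop:perturb}).

That mean is the multiplier $T_\eta$, so on outliers the rotation acts like a
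tensor product with $\kappa_\eta$. But the rotation preserves Haar measure.
An outlier would therefore survive any number of tensor products with
$\kappa_\eta$, contradicting Fell's principle \eqref{eq:Fell}.

\subsection{Annihilation Operators}

Let $\mathcal F$ be the space of polynomials in $z\in\C^n$, with the inner
product given by the standard complex Gaussian measure. Let $\mathcal F_p$ be
the subspace of degree at most $p$. The adjoint of
$\partial_a=\partial/\partial z_a$ is multiplication by $z_a$. For $v\in\SU$,
define
\[
 A_v=\sum_a\J(vT_av^*)\otimes\partial_a,\qquad A=A_1,\qquad
 D_v=\sum_a\J(vT_av^*)\J(T_a).
\]

\begin{proposition}\label{prop:fock}
If $\eps$ is small enough, depending only on $w$ and $\beta$, then all unit
vectors $\Phi\in\ran Q\otimes\mathcal F_p$ satisfy
\[
 \|A\Phi\|=o(1),\qquad\|A^*\Phi\|\le1+o(1).
\]
\end{proposition}

The same bounds then hold for every $A_v$, since $A_v$ is obtained from $A$
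by a rotation of $z$.

\subsubsection{Approximate Commutation Relations}

Let $\xi$ be a Haar random conjugate of a fixed element of $\g$, chosen so
that $\Tr\xi^2=n$ and $\|\xi\|\le2\sqrt N$. Then
\begin{equation}\label{eq:xi}
 \E\,\xi\otimes\xi=\sum_aT_a\otimes T_a,\qquad
 \E|\Tr\xi X|\le|X|_2\quad(X\in\g).
\end{equation}

\begin{lemma}\label{lem:words}
A product of operators $\J(X_i)$ with $\nm{X_i}\le1$ has norm $\prec1$ on
$\ran Q$. The norm is $\prec\hbar$ if two adjacent factors are replaced by
their commutator. It is $\prec\hbar^{1/4}$ if a factor $D_v$ with
$|\tr v|\le N^{-1/2}$ is inserted.
\end{lemma}

\begin{proof}
The first two claims follow from Proposition \ref{prop:linear} and
\eqref{eq:product}. Let $X_\pm=v\xi v^*\pm\xi$ and
$\chi=(|\Tr v|^2-1)/n=O(1/N)$. The measure
$\mu=\frac14\law(X_+)-\frac14\law(X_-)-\chi\law(\xi)$ satisfies the
hypothesis of Proposition \ref{prop:quad}, with $t^2=O(\hbar)$ by
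\eqref{eq:xi}. Moreover, on $V_\pi$,
\[
 D_v=\E\J(v\xi v^*)\J(\xi)
 =\int\J(X)^2d\mu(X)+\chi+\tfrac12\E[\J(v\xi v^*),\J(\xi)].
\]
So $\|D_vQ\|\prec\hbar^{1/2}$. In a product, we move $D_v$ to the right end,
at a cost $\prec\hbar$. If $W$ is the product of the other factors, then
$\|WD_vQ\|^2\le\|D_vQ\|\,\|W^*WD_vQ\|\prec\hbar^{1/2}$.
\end{proof}

Let $\Phi$ be a vector-valued polynomial of degree at most $p$ and norm one.
Let $\PP_\Phi$ be the probability measure with density $\|\Phi(z)\|^2$
relative to the Gaussian measure. By hypercontractivity
\cite[Theorem 5.10]{Ja}, this density has $L^2$ norm at most $3^p$. If $f$ is
$1$-Lipschitz with Gaussian mean $\E f$, then Gaussian concentration and
Cauchy--Schwarz give $\PP_\Phi(|f-\E f|>u)\le2\cdot3^pe^{-u^2/2}$. Hence
\begin{equation}\label{eq:tilted}
 \|f-\E f\|_{L^j(\PP_\Phi)}\le C_j\sqrt p.
\end{equation}
Put $Z=\sum_az_aT_a$. Its norms have Gaussian means $\E|Z|_2\le N$ and
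$\E\|Z\|=O(\sqrt N)$. By \eqref{eq:tilted} and \eqref{eq:small}, $\nm Z$ is
$O(1)$ in every $L^j(\PP_\Phi)$.

\begin{lemma}\label{lem:quantize}
Let $\Theta$ be an operator-valued $j$-linear map on $\g_\C$ such that
$\|\Theta(X_1,\dots,X_j)\|\le\prod_i\nm{X_i}$. Then
\[
 \sum_{a_1,\dots,a_j}\Theta(T_{a_1},\dots,T_{a_j})\otimes
 \partial_{a_1}^{\#}\cdots\partial_{a_j}^{\#}
\]
has norm at most $C_j$ on polynomials of degree at most $p$. Here each
$\partial^\#$ is $\partial$ or $\partial^*$, and these factors may be taken
in any order.
\end{lemma}

\begin{proof}
Move all factors $\partial$ to the left, using
$[\partial_a,\partial_b^*]=\delta_{ab}$. By \eqref{eq:xi}, each contraction
replaces two arguments by an independent copy of $\xi$, over which we
average. A term ordered in this way maps $\Phi$ to the orthogonal projection
onto polynomials in $z$ of the function
$z\mapsto\Theta(X_1,\dots,X_j)\Phi(z)$, where each $X_i$ is $Z$, $Z^*$ or a
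copy of $\xi$. The moment bounds on $\nm Z$ conclude the proof.
\end{proof}

We have
\begin{align*}
 [A_v,A]&=\sum_{a,b}[\J(vT_av^*),\J(T_b)]\otimes\partial_a\partial_b,\\
 [A_v,A^*]&=D_v+\sum_{a,b}[\J(vT_av^*),\J(T_b)]\otimes\partial_b^*\partial_a,
\end{align*}
with $D_1=1$ on $V_\pi$ and $D_v^*=D_{v^*}$. For $g\in\F$, write
$A_g=A_{g(\U)}$ and $\mathsf n_g=A_g^*A_g$, and let $\mathsf n=A^*A$. Lemmas
\ref{lem:words} and \ref{lem:quantize} give, for unit vectors
$\Phi\in\ran Q\otimes\mathcal F_p$,
\begin{gather}
 \|\mathsf n_g^j\Phi\|\prec1,\qquad
 \|(A_gA_g^*-\mathsf n_g-1)\Phi\|\prec\hbar,\label{eq:CCR1}\\
 \|[\mathsf n_g,\mathsf n]\Phi\|\prec\hbar^{1/4}\qquad
 (1\le|g|\le\log N).\label{eq:CCR2}
\end{gather}

\subsubsection{Proof of Proposition \ref{prop:fock}}

Let $\omega=(w/s)^{2R}$ with $R=\lfloor b_0\log N\rfloor$. We choose $b_0>0$,
depending only on $w$ and $\beta$, so that $\omega$ is supported on words of
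length at most $\frac12\log N$ and $\|\omega\|_{\ell^1}\le\hbar^{-1/8}$ for
all $s>s_w$. Also $\|\omega\|_{\ell^2}\le\|\lambda(\omega)\|\le4^{-R}$. So
there is $b>0$, depending only on $w$ and $\beta$, such that
\begin{equation}\label{eq:omega}
 \|\omega\|_{\ell^2}+\hbar^{1/4}\|\omega\|_{\ell^1}\le N^{-b}.
\end{equation}
We first prove that
\begin{equation}\label{eq:occupation}
 \sum_g\omega_g\langle\Phi,\mathsf n_g\Phi\rangle\prec N^{-b}.
\end{equation}

For a matrix $X$, write $X_g=g(\U)Xg(\U)^*$. Let
$\phi_z=\Phi(z)/\|\Phi(z)\|\in\ran Q$. Then
\[
 \|A_g^*\Phi\|^2=\int\|\J(Z_g)\phi_z\|^2\,d\PP_\Phi(z).
\]
Write $Z=\tilde X+i\tilde Y$ with $\tilde X,\tilde Y\in\g$, and let $X,Y$ be
the points of $\mathcal T$ nearest to $\tilde X,\tilde Y$ for $|\cdot|_2$.
The following error terms are meant in every $L^j(\PP_\Phi)$. The distance
from $\tilde X$ to $\mathcal T$ is $1$-Lipschitz with Gaussian mean $O(1)$.
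By \eqref{eq:tilted}, $|\tilde X-X|_2=O(\sqrt p)$, and so
$\nm{\tilde X-X}=O(\hbar)$ by \eqref{eq:small}. The same holds for $Y$. Lemma
\ref{lem:words} then gives
\begin{equation}\label{eq:XY}
 \Big|\,\|A_g^*\Phi\|^2-\int\big\langle\phi_z,
 \big(\J(X_g)^2+\J(Y_g)^2\big)\phi_z\big\rangle\,d\PP_\Phi\Big|\prec\hbar.
\end{equation}
Applying \eqref{eq:tilted} to the $2$-Lipschitz functions
$|\tilde X_g\pm\tilde X_h|_2$ and polarizing, we also get
\[
 \Tr X_gX_h=\tfrac12\big(|\Tr(g^{-1}h)(\U)|^2-1\big)+O(N\sqrt p).
\]
Thus $\Tr X^2=n/2+O(\hbar^2N^2)$. Since $\U$ is good,
$\Tr X_gX_h=O(\hbar^2N^2)$ for distinct $g,h$ in the support of $\omega$. For
each $z$, we apply Proposition \ref{prop:quad} to
\[
 \mu=\sum_g\omega_g\delta_{X_g}
 -\|\omega\|_{\ell^1}\frac{\Tr X^2}n\law(\xi).
\]
The corresponding $t^2$ has mean
$O(\|\omega\|_{\ell^2}^2+\hbar\|\omega\|_{\ell^1}^2)$ under $\PP_\Phi$. By
\eqref{eq:omega},
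\[
 \Big|\sum_g\omega_g\int\langle\phi_z,\J(X_g)^2\phi_z\rangle\,d\PP_\Phi
 -\tfrac12\|\omega\|_{\ell^1}\Big|\prec N^{-b}.
\]
The same holds for $Y$. With \eqref{eq:XY}, this gives
$|\sum_g\omega_g(\|A_g^*\Phi\|^2-1)|\prec N^{-b}$, and \eqref{eq:occupation}
follows from \eqref{eq:CCR1}.

Fix an integer $j\ge\max(2,4/b)$. By H\"older's inequality, \eqref{eq:CCR1}
and $\|\omega\|_{\ell^1}\le N$,
\begin{equation}\label{eq:second}
 \sum_g\omega_g\|\mathsf n_g\Phi\|^2\le
 \Big(\sum_g\omega_g\langle\Phi,\mathsf n_g\Phi\rangle\Big)^{1-\frac1j}
 \Big(\sum_g\omega_g\langle\Phi,\mathsf n_g^{j+1}\Phi\rangle\Big)^{\frac1j}
 \prec N^{-b/4}.
\end{equation}

We now use once more that $\Phi$ is an outlier. We have
$Q\le(x_\pi(\U)/s)^{2R}=\sum_g\omega_gu_g$, where $u_g$ is the tensor product
of a contraction of $\C^q$ with $\pi(g(\U))$. Hence
\[
 \|A\Phi\|^4=\langle\Phi,Q\mathsf n\Phi\rangle^2
 \le\langle\mathsf n\Phi,Q\mathsf n\Phi\rangle
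 \le\sum_g\omega_g|\langle\Phi,\mathsf nu_g\mathsf n\Phi\rangle|.
\]
The term $g=1$ is $\prec\omega_1\le N^{-b}$. For the other terms, the
relations $\mathsf nu_g=u_g\mathsf n_{g^{-1}}$ and
$u_g\mathsf n=\mathsf n_gu_g$ give
\[
 \mathsf nu_g\mathsf n=\mathsf n_gu_g\mathsf n_{g^{-1}}
 +u_g[\mathsf n_{g^{-1}},\mathsf n].
\]
By \eqref{eq:CCR2} and \eqref{eq:omega}, the commutators contribute
$\prec N^{-b}$. Since $\omega_g=\omega_{g^{-1}}$, the rest is at most the
left side of \eqref{eq:second}.

We have shown that $\|A\Phi\|^4\le N^{C\eps-b/4}$, where $C$ and $b$ depend
only on $w$ and $\beta$. This tends to zero if $\eps$ is small enough. The
bound on $A^*\Phi$ then follows from \eqref{eq:CCR1}.\qed

\medskip

From now on, $\eps=\eps(w,\beta)$ is fixed so that Proposition
\ref{prop:fock} holds and the bound $\|D_vQ\|\prec\hbar^{1/4}$ of Lemma
\ref{lem:words} is $o(1)$.

\subsection{Gaussian Perturbations}\label{sec:perturb}

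For a random matrix $Y$, let $\|Y\|_{(p)}=(\E\tr|Y|^{2p})^{1/2p}$. Fix
$\eta>0$, and let $t>0$ satisfy $|tc/(2\eta)-1|\le1/N$. Let
$\zeta_1,\dots,\zeta_L$ be independent standard Gaussian vectors in $\g$, and
put
\begin{equation}\label{eq:Uprime}
 \U'=\big(e^{i\sqrt t\,\zeta_\ell}U_\ell\big)_{\ell\le L}.
\end{equation}

\begin{proposition}\label{prop:perturb}
We have
\begin{equation}\label{eq:close}
 \big\|\big(x_\pi(\U')-x_\pi(\U)\big)Q\big\|_{(p)}
 \le6\sqrt\eta\sum_gw_g|g|.
\end{equation}
Moreover, for each fixed $y\in\mathrm M_q(\C)\otimes\C[\F]$,
\begin{equation}\label{eq:mean}
 \big\|Q\big(y_\pi(\U')-(T_\eta y)_\pi(\U)\big)Q\big\|_{(p)}=o(1).
\end{equation}
\end{proposition}

\begin{proof}
We use the classical realization of Gaussian variables on Fock space; see
\cite{BKNPW} for its systematic use in matrix concentration. In the state
$1\in\mathcal F$, the commuting operators $\partial_a+\partial_a^*$ are
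independent standard Gaussians. So if $Y$ is a Gaussian series with Hermitian
coefficients $Y_a$, then $\E\tr Y^{2p}$ is the average of
$\|(\sum_aY_a\otimes(\partial_a+\partial_a^*))^p(\psi\otimes1)\|^2$ over an
orthonormal basis of vectors $\psi$. Only polynomials of degree at most $p$
occur. Hence $\|Y\|_{(p)}$ is at most twice the norm of
$\sum_aY_a\otimes\partial_a$ on such polynomials. For general $Y_a$, a
Hermitian dilation gives the same bound, with the larger of the norms for
$(Y_a)$ and $(Y_a^*)$. Proposition \ref{prop:fock} therefore implies that
\begin{equation}\label{eq:gauss}
 \|\J(\zeta_\ell)\pi(v)Q\|_{(p)}\le3,\qquad
 \big\|Q\big(M\otimes\pi(v)\J(\zeta_\ell)\pi(v')\big)Q\big\|_{(p)}=o(1),
\end{equation}
uniformly over $v,v'\in\SU$ and contractions $M$ of $\C^q$.

Replace the letters of $g$ one at a time, starting from the left. This writes
$\pi(g(\U'))-\pi(g(\U))$ as a sum of $|g|$ terms. Each is a contraction times
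$\sqrt{tc}\,\J(\zeta_\ell)\pi(v)$, with $v$ deterministic. As
$\sqrt{tc}\le2\sqrt\eta$, \eqref{eq:close} follows from \eqref{eq:gauss}.

For \eqref{eq:mean}, we may assume that $y=M\otimes g$. For $\theta\in\g^L$,
let $F(\theta)=\pi\big(g((e^{i\theta_\ell}U_\ell)_\ell)\big)$. The
Maurey--Pisier inequality \cite[Theorem 2.2]{Pi86} gives, for a smooth
matrix-valued function $f$ with bounded derivative,
\[
 \|f(\zeta)-\E f(\zeta)\|_{(p)}\le2\|Df(\zeta)[\zeta']\|_{(p)},
\]
where $\zeta'$ is an independent copy of $\zeta$. By Duhamel's formula, the
derivative of $F(\sqrt t\zeta)$ in the direction $\zeta'$ is an average of
sums of $|g|$ terms $\pm i\sqrt{tc}\,\pi(v)\J(\zeta_\ell')\pi(v')$, with
$v,v'$ independent of $\zeta'$. By \eqref{eq:gauss}, we may thus replace
$\pi(g(\U'))$ in \eqref{eq:mean} by its expectation.

It remains to compute that expectation. Apply Duhamel's formula twice, and
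move both factors $J(T_a)$ to the right. This shows that
$F(\theta)^{-1}\nabla^2F(\theta)$, where $\nabla^2$ is the Laplacian, is a
sum over pairs $(i,i')$ of positions in $g$ that carry the same generator.
Each term is an average of operators
\[
 \pm\sum_aJ(v_iT_av_i^*)J(v_{i'}T_av_{i'}^*),
\]
with a minus sign when $i=i'$. Here $v_i$ is within
$O(\max_\ell\|\theta_\ell\|)$ of $h_i(\U)^{-1}$. The word $h_i$ is the suffix
of $g$ that starts at position $i$ if that letter is a generator, and at
position $i+1$ if it is an inverse generator. As $g$ is reduced,
$h_i\ne h_{i'}$ for distinct positions carrying the same generator. By
\eqref{eq:column},
\[
 \nabla^2F(\theta)=cF(\theta)\Big(-|g|+\sum\pm D_{h(\U)}
 +O\big(\max_\ell\|\theta_\ell\|\big)\Big),
\]
where the sum runs over a fixed finite list of words $h\ne1$. We know that
$\|D_{h(\U)}Q\|=o(1)$, and $\E\|\sqrt t\zeta_\ell\|=O(\sqrt{N/c})=o(1)$. By
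the heat equation, $\varphi(u)=\E F(\sqrt u\zeta)Q$ satisfies
$\varphi'=-\frac12c|g|\varphi+o(c)$ in operator norm on $[0,t]$. Therefore
$\varphi(t)=e^{-\eta|g|}\varphi(0)+o(1)$, as required.
\end{proof}

\subsection{Stationarity and Fell's Principle}

We keep $w$, $\beta$ and $\eps$ fixed, and return to random tuples.

\begin{definition}
Property $\mathrm H_w(\alpha)$ is the following statement. For every
$x\in\C[\F]$ dominated by $w$ and every $s>s_w$, with overwhelming
probability, $\|x_\pi(\U_N)\|\le s$ for all $\pi\in\widehat G_N$ with
$\log d_\pi\le N^\alpha$.
\end{definition}

For large $N$, let $\mathcal P_N\subset\widehat G_N$ be a finite set, with an
integer $p_\pi$ for each of its elements. We assume that:
\begin{enumerate}[(i)]
\item each pair $(\pi,p_\pi)$ is admissible;
\item $\sum_{\pi\in\mathcal P_N}e^{-p_\pi}=O(N^{-\infty})$;
\item the numbers $\log c_\pi$, $\pi\in\mathcal P_N$, lie in an interval of
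length $N^3$.
\end{enumerate}

\begin{definition}
A family of random matrices $(Y_\pi)$ is \emph{essentially bounded by $b$} if
there is a constant $C$ such that, with overwhelming probability, every
$Y_\pi$ with $\pi\in\mathcal P_N$ has at most $Ce^{-p_\pi}d_\pi$ singular
values larger than $b$.
\end{definition}

\begin{proposition}\label{prop:step}
Assume $\mathrm H_w(\alpha)$ and \textup{(i)--(iii)}. If $x\in\C[\F]$ is
dominated by $w$, then $(x_\pi(\U_N))$ is essentially bounded by every
$b>s_w$.
\end{proposition}

\begin{proof}
For $y\in\mathrm M_q(\C)\otimes\C[\F]$, let $\|y\|_*$ be the infimum of the
essential bounds of $(y_\pi(\U_N))$. A matrix has at most $r$ singular values
larger than $b$ exactly when it is the sum of a matrix of rank at most $r$
and a matrix of norm at most $b$. Hence $\|\cdot\|_*$ is a $C^*$-seminorm for
each $q$, and $\|e_{11}\otimes y\|_*=\|y\|_*$. By uniqueness of the
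$C^*$-norm on matrices over a $C^*$-algebra, there is a unitary
representation $\rho$ of $\F$ with $\|y\|_*=\|\rho(y)\|$ for all $q$ and $y$.

Fix $s>s_0>s_w$ and $\eta>0$, and put $s'=s+20\sqrt\eta\sum_gw_g|g|$. We
claim that every $x\in\mathrm M_q(\C)\otimes\C[\F]$ dominated by $w$
satisfies
\begin{equation}\label{eq:chain}
 \|\rho(x)\|\le\max\big(s',\,\|(\rho\otimes\kappa_\eta)(x)\|\big).
\end{equation}

Let $b$ exceed the right side, and let $\delta>0$. For $j$ large enough,
$y=(x/b)^{2j}$ satisfies $\|(\rho\otimes\kappa_\eta)(y)\|<\delta$. By
\eqref{eq:compress}, $\|T_\eta y\|_*<\delta$.

Write $\U=\U_N$. For each $\pi\in\mathcal P_N$, choose an integer power $t$
of $1+1/N$ with $|tc_\pi/(2\eta)-1|\le1/N$, and define $\U'$ by
\eqref{eq:Uprime}. Each $\U'$ is Haar distributed, and each pair $(\U,\U')$
is exchangeable. By (iii), only $O(N^4)$ different tuples $\U'$ occur. By
$\mathrm H_w(\alpha)$, Lemma \ref{lem:traces} and a union bound, $\U$ and all
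the $\U'$ are good with overwhelming probability. The same union bound shows
that $((T_\eta y)_\pi(\U'))$ is essentially bounded by $\delta$.

Let $Q$ and $Q'$ be the outlier projections of $x$ at $\U$ and $\U'$. If
$\|Y\|_{(p)}\le u$, then by Markov's inequality, with probability at least
$1-e^{-p}$, the proportion of singular values of $Y$ above $eu$ is at most
$e^{-p}$. We apply this to \eqref{eq:close} conditionally on $\U$, and to
\eqref{eq:mean} conditionally on $\U'$, with the roles of the two tuples
exchanged. By (ii), we obtain that
\begin{itemize}
\item $\big((x_\pi(\U')-x_\pi(\U))Q\big)$ is essentially bounded by $s'-s$;
\item $\big(Q'y_\pi(\U)Q'\big)$ is essentially bounded by $2\delta$.
\end{itemize}

Let $Q_b=\one[\,|x_\pi(\U)|\ge b\,]$. Then $Q_b\le Q$ and $Q_b\le y_\pi(\U)$,
so $(Q'Q_b)$ is essentially bounded by $\sqrt{2\delta}$. Consider the event
on which these bounds hold, and suppose that the rank of $Q_b$ exceeds a
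sufficiently large constant times $e^{-p_\pi}d_\pi$. Counting dimensions, we
find a unit vector $\psi\in\ran Q_b$ such that
\[
 \|(x_\pi(\U')-x_\pi(\U))\psi\|\le s'-s,\qquad\|Q'\psi\|\le\sqrt{2\delta}.
\]
Then
\[
 b\le\|x_\pi(\U)\psi\|\le s'-s+\|x_\pi(\U')\psi\|
 \le s'+\|w\|_{\ell^1}\sqrt{2\delta}.
\]
This is false if $\delta$ was chosen small enough. Hence $\|x\|_*\le b$,
which proves \eqref{eq:chain}.

Now let $x\in\C[\F]$ be dominated by $w$, and put
$b_i=\|(\rho\otimes\kappa_\eta^{\otimes i})(x)\|$. For every finite rank
projection $P$, the element
$\sum_gx_gP\kappa_\eta^{\otimes i}(g)P\otimes g$ is dominated by $w$.
Applying \eqref{eq:chain} to it and taking the supremum over $P$, we get
$b_i\le\max(s',b_{i+1})$. By \eqref{eq:Fell}, $b_i\le\|\lambda(x)\|\le s_w$
for large $i$. Thus $\|x\|_*=b_0\le s'$. Finally, let $\eta\to0$ and
$s\to s_w$.
\end{proof}

\subsection{Conclusion of the Proof}\label{sec:conclusion}

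We first check $\mathrm H_w(1/43)$. If $\log d_\pi\le N^{1/43}$, then
$k_\pi\le16N^{1/43}$ for large $N$, by Lemma \ref{lem:weights}. The maximum
of $\|x_\pi(\U)\|$ over these $\pi$ is therefore a bounded
$O(N^{1/43})$-Lipschitz function of $\U$. By Theorem \ref{th:MdlS}, its mean
tends to $\|\lambda(x)\|\le s_w$. The claim follows from \eqref{eq:conc}.

Assume $\mathrm H_w(\alpha)$ with $1/43\le\alpha<\beta$, and let
$\alpha'=\min(\alpha+\eps,\beta)$. Take
\[
 \mathcal P_N=\{\pi:N^\alpha<\log d_\pi\le N^{\alpha'}\},\qquad
 p_\pi=\lceil9\log d_\pi\rceil.
\]
Lemma \ref{lem:weights} gives (i) and (iii). It also gives
$\sum_\pi e^{-p_\pi}\le4\exp(-N^\alpha)$, hence (ii). Moreover
$e^{-p_\pi}d_\pi\to0$ uniformly, so an essential bound is a bound on the
operator norm. Proposition \ref{prop:step} thus yields
$\mathrm H_w(\alpha')$. Since $\eps$ does not depend on $\alpha$, we reach
$\mathrm H_w(\beta)$ after finitely many steps. This holds for every weight
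$w$ and every $\beta<2$.

Let $0\ne y\in\C[\F]$ be supported on words of length at most $R$. Put
$x=(y^*y)^j$ and $w_g=|x_g|$. By \eqref{eq:RD},
\begin{equation}\label{eq:power}
 s_w\le2(2jR+1)^{3/2}\|x\|_{\ell^2}\le2(2jR+1)^{3/2}\|\lambda(y)\|^{2j}.
\end{equation}
Given $\delta>0$, we can therefore choose $j$ such that
$s_w<(\|\lambda(y)\|+\delta)^{2j}$. By $\mathrm H_w(\alpha)$ and the
Borel--Cantelli lemma, almost surely
\[
 \limsup_{N\to\infty}\ \max_{\pi\in\widehat G_N,\ \log d_\pi\le N^\alpha}
 \|y_\pi(\U_N)\|\le\|\lambda(y)\|.
\]
By approximation, this holds on a single event for all $y$.

On that event, take any sequence $\pi_N$ in the allowed range and any free
ultrafilter. The limit of $\|y_{\pi_N}(\U_N)\|$ along the ultrafilter is a
nonzero $C^*$-seminorm bounded by $\|\lambda(y)\|$. The reduced $C^*$-algebra
of $\F$ is simple, by Powers' theorem \cite{Po}. So this seminorm equals
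$\|\lambda(y)\|$, which proves \eqref{eq:main}.\qed

\section{Proofs of Corollary \ref{cor:tensor} and Theorem \ref{th:all}}
\label{sec:cor}

\subsection{Tensor Powers}

\begin{proof}[Proof of Corollary \ref{cor:tensor}]
Choose an $N$-th root of $\det U_\ell$ uniformly at random. This writes
$U_\ell$ as a scalar times a Haar distributed element of $\SU$. The
irreducible constituents under consideration are nontrivial, and have
dimension at most $\exp(N^\alpha\log N)$. So Theorem \ref{th:main} applies to
them, with any exponent in $(\alpha,2)$.

The scalars replace $y$ by $y^\chi=\sum_g\chi(g)y_gg$, for a character $\chi$
of $\F$ that depends on $N,K_1,K_2$. We have
$\|\lambda(y^\chi)\|=\|\lambda(y)\|$. The elements $y^\chi$ form a compact
set in a finite dimensional space, so the convergence in \eqref{eq:main} is
uniform over them. The value $2\sqrt{2L-1}$ is Kesten's \cite{Ke}.
\end{proof}

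\subsection{Representations of Arbitrary Dimension}

\begin{proof}[Proof of Theorem \ref{th:all}]
Fix $\beta\in(\max(\alpha,1),2)$. Choose $x=(y^*y)^j$ and $w$ as in
\eqref{eq:power}, with $s_w<(\|\lambda(y)\|+\delta)^{2j}$. If
$\log d_{\pi_N}\le N^\beta$, the result follows from $\mathrm H_w(\beta)$.

For the other values of $N$, take $\mathcal P_N=\{\pi_N\}$ and
$p=\lceil N^\beta\rceil$. Lemma \ref{lem:weights} gives $Nk^2/c\le2N^2$ and
$k\log N\ge N^\beta$. So (i)--(iii) hold when the exponent $\alpha$ of
Section \ref{sec:setting} is taken to be $2-\eps$. Since
$\mathrm H_w(2-\eps)$ was proved in Section \ref{sec:conclusion}, Proposition
\ref{prop:step} applies. With overwhelming probability, the proportion of
eigenvalues of $x_{\pi_N}(\U_N)$ above $(\|\lambda(y)\|+\delta)^{2j}$ is
$O(\exp(-N^\beta))$. This is at most $\exp(-N^\alpha)$ for large $N$.
\end{proof}

\section{Discussion}\label{sec:discussion}

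\subsection{The Exponent Two}

The equidistribution estimates of Section \ref{sec:outliers} end up holding
in representations of arbitrarily large dimension, since a sample of $O(N^2)$
legs always suffices. The restriction $\alpha<2$ comes from
\eqref{eq:tilted}: the order of the moment must be smaller than the number of
Gaussian variables.

The same threshold appears for polynomials with arbitrary matrix
coefficients. There, Pisier showed that strong convergence of Gaussian
matrices can fail for coefficients of dimension $\exp(CN^2)$; see \cite{Pi14}
and \cite[Appendix A]{CGvH}. We know of no such obstruction for
representations, and we do not claim that the exponent in Theorem
\ref{th:main} is optimal.

\subsection{All Representations}

We have not proved \eqref{eq:main} with the maximum taken over all of
$\widehat G_N$. That statement would imply that, for large $N$, most tuples
in $\SU$ act on $L^2(\SU)$ with a spectral gap. The corresponding question
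for $\mathcal{SU}_2$ was raised by Gamburd, Jakobson and Sarnak \cite{GJS}.
Theorem \ref{th:all} shows that in any given representation, outliers can
typically make up only a proportion $\exp(-N^{2-o(1)})$ of the spectrum.

\end{document}
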